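\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\mult}{\mathrm{m}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Howe duality via the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F27, Secondary 22E50}
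\keywords{Howe duality, theta correspondence, stable range, quaternionic dual pair}

\begin{abstract}
We give a short proof of the Howe duality conjecture, and of the compatibility of theta lifts with contragredients, over a non-archimedean local field of characteristic not $2$. One argument covers all irreducible dual pairs and all residual characteristics.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Fix a non-archimedean local field $F$ with $\operatorname{char}F\neq2$, a non-trivial character $\psi$ of $F$, and a symplectic $F$-space $W$. The Heisenberg group $\rH(W)$ is $W\times F$ with the law $(x,s)(y,t)=(x+y,s+t+\la x,y\ra)$. Its irreducible smooth representation $\omega=\omega_\psi$ with central character $\psi$ carries the Weil representation of the metaplectic group $\wt{\Sp}(W)$.

Let $(G,G')$ be an irreducible reductive dual pair in $\Sp(W)$, of type I or II, in the sense of \cite{H1,GS}. The inverse images $\wt G$ and $\wt G'$ in $\wt{\Sp}(W)$ commute \cite[Chapter 2, Lemma II.5]{MVW}. Only genuine representations can occur in $\omega$, so for a covering group we let $\Irr$ stand for the set of classes of genuine irreducible smooth representations. These are admissible. Given $\pi\in\Irr(\wt G)$, the representation
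\[
 \Theta_\psi(\pi):=(\omega_\psi\otimes\pi^\vee)_{\wt G}
\]
of $\wt G'$ has finite length \cite{K,MVW}, and its largest semisimple quotient is the theta lift $\theta_\psi(\pi)$. Our aim is a new proof of the following theorem, which is the main result of Gan and Sun \cite[Theorem 1.2]{GS}.

\begin{thm}\label{T:main}
For all $\pi,\pi_1,\pi_2\in\Irr(\wt G)$:
\begin{itemize}
\item $\theta_\psi(\pi)$ is zero or irreducible;
\item $\theta_\psi(\pi_1)\cong\theta_\psi(\pi_2)\neq0$ implies $\pi_1\cong\pi_2$;
\item $\theta_\psi(\pi)^\vee\cong\theta_{\bar\psi}(\pi^\vee)$.
\end{itemize}
The same holds with $G$ and $G'$ interchanged.
\end{thm}

The first two assertions form Howe's duality conjecture. Waldspurger \cite{W} proved it in odd residual characteristic, using lattice models. Without that restriction it is due to M\'inguez \cite{Mi} for type II pairs, to Gan and Takeda \cite{GT} for orthogonal-symplectic and unitary pairs, and to Gan and Sun \cite{GS} for quaternionic pairs. Droschl \cite{D2} has since derived the unitary and non-metaplectic orthogonal-symplectic cases from his multiplicity one theorem \cite{D1}.

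The proofs in \cite{GT,GS,D2} all start from the doubling see-saw. They rely on the structure theory of degenerate principal series (\cite{KR,Y}, for example), and they need an induction to deal with the boundary of these series. They also use either the MVW-involution or the conservation relation of Sun and Zhu \cite{SZ}. We need none of this, and we do not use Kudla's filtration either. Instead we map the duals of both groups into the dual of a third group.

Write $\pi^h:=\overline{\pi^\vee}$ for the Hermitian dual of $\pi$. For $\pi'\in\Irr(\wt G')$, put
\[
 \mult(\pi,\pi'):=\dim\Hom_{\wt G'}(\Theta_\psi(\pi),\pi').
\]
This number is the dimension of the space of invariant linear forms on $\omega\otimes\pi^\vee\otimes\pi'^\vee$, so its definition is symmetric in the two groups.

\begin{prop}\label{P:main}
After interchanging $G$ and $G'$ if necessary, there are a covering $\wt\GG$ of a classical group and injective maps
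\[
 \Irr(\wt G)\xrightarrow{\ \Sigma\ }\Irr(\wt\GG)\xleftarrow{\ \Sigma'\ }\Irr(\wt G'),
\]
both commuting with Hermitian duals, such that
\[
 \mult(\pi,\pi')=\begin{cases}1&\text{if }\Sigma(\pi)\cong\Sigma'(\pi'),\\ 0&\text{otherwise.}\end{cases}
\]
\end{prop}

\noindent{\bf Proof that Proposition \ref{P:main} implies Theorem \ref{T:main}.}
The multiplicity of $\pi'$ in $\theta_\psi(\pi)$ is $\mult(\pi,\pi')$. Hence the injectivity of $\Sigma'$ gives the first assertion, and that of $\Sigma$ gives the second. The proposition also shows that $\mult(\pi^h,\pi'^h)=\mult(\pi,\pi')$, that is, $\theta_\psi(\pi^h)\cong\theta_\psi(\pi)^h$. As $\omega_{\bar\psi}$ is the complex conjugate of $\omega_\psi$, we get
\[
 \theta_{\bar\psi}(\pi^\vee)\cong\overline{\theta_\psi(\pi^h)}\cong\theta_\psi(\pi)^\vee .
\]
This reasoning is symmetric in $G$ and $G'$. \qed

\medskip

The group $\GG$ lies in the Witt tower of $G'$, high enough for $(G,\GG)$ to be in the stable range. The representation $\Sigma(\pi)$ is the constituent of maximal rank in the big theta lift of $\pi$ to $\wt\GG$. The representation $\Sigma'(\pi')$ is the socle of $\sigma\rtimes\pi'$ for an explicit character $\sigma$. The link between them is the formula
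\[
 \mult(\pi,\pi')=\dim\Hom_{\wt\GG}(\Sigma(\pi),\sigma\rtimes\pi')
\]
of Proposition \ref{P:transfer}. Its proof rests on the uniqueness of Haar measure and the fact that the singular matrices form a null set.

\medskip

\noindent{\bf Remarks}: (a) From the theory of the Weil representation we use only the formulas of the mixed model. In particular, no case of Howe duality is assumed, even in the stable range. Besides basic facts on smooth representations, the other inputs are the geometric lemma, Casselman's duality for Jacquet modules, and Zelevinsky's classification. These three are stated in Section \ref{S:socle}.

(b) Several ingredients are borrowed. The construction of $\Sigma(\pi)$ is a non-unitary version of the construction of low rank representations by Howe \cite{H2} and Li \cite{L}, and the integral in Lemma \ref{L:dual} is Li's. Mapping to an induced representation by evaluation at $0$ goes back to Rallis \cite{R} and Kudla \cite{K}, and Kudla and Rallis \cite{KR} studied the image of such a map through its non-degenerate Fourier coefficients. Lemma \ref{L:data} adapts the derivative argument of Jantzen \cite[Lemma 2.1.2]{J}; see also \cite{LM,LT,A}. For a single character, that argument appears in \cite{GT} and \cite[Proposition 3.1]{GS}.

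(c) Descent from high in a Witt tower is used in \cite{BH}, forms of Li's kind in \cite{Ch}, and irreducible socles in \cite{Wu}, in each case with Howe duality taken as known. To our knowledge, Proposition \ref{P:transfer} and its use to prove Howe duality are new.

\section{\bf A larger dual pair}\label{S:model}

We describe $(G,G')$ by means of Howe's classification (\cite[Section 5]{H1}, \cite[Chapter 1]{MVW}). There is a finite-dimensional $F$-algebra $D$ with an involution $\iota$. In type I it is a division algebra. In type II it is $D_0\times D_0^{\mathrm{op}}$, where $D_0$ is a division algebra and $\iota$ exchanges the factors. There are also free right $D$-modules $U$ and $V$, of ranks $n\geq1$ and $m\geq1$, carrying non-degenerate $\epsilon$-Hermitian and $(-\epsilon)$-Hermitian forms respectively ($\epsilon=\pm1$). The groups $G=\rG(U)$ and $G'=\rG(V)$ are their isometry groups, and
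\[
 W=\Hom_D(V,U),\qquad \la x,y\ra=\tr(x^*y).
\]
Here $x^*$ is the adjoint of $x$, and $\tr$ is the reduced trace followed by a non-zero $\iota$-invariant $F$-linear form on the center of $D$.

We push out all metaplectic covers along $\{\pm1\}\subset\CC^1$. This does not affect genuine representations or their Hermitian duals. A lift of $g\in\Sp(W)$ is now any unitary operator on $\omega$ which induces $g$ on $\rH(W)$. Note that the action of $\wt G$ on $\omega\otimes\pi^\vee$ factors through $G$.

The following notation applies to $V$ and to every other non-degenerate $(-\epsilon)$-Hermitian module. For a totally isotropic submodule $Y$, choose a decomposition $V=Y\oplus V_Y\oplus Y^*$ with $Y^*$ totally isotropic and dual to $Y$, and $V_Y$ orthogonal to both. The stabilizers of $Y$ and $Y^*$ are opposite parabolic subgroups with Levi factor $\GL(Y)\times\rG(V_Y)$. For $a\in\GL(Y)$, let $\nu(a)$ be the factor by which $a$ scales a Haar measure on $Y$. In type II, $Y$ need not be free. There $\GL(Y)$ is a product of two general linear groups, the parabolic subgroup has three diagonal blocks, and statements about $\GL(Y)$ are to be read factor by factor.

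The mixed model \cite[Chapter 2, II.7]{MVW} realizes the Weil representation for $(U,V)$ on the functions $\phi$ on $\Hom_D(Y,U)$ with values in the Weil representation for $(U,V_Y)$. We always lift $a\in\GL(Y)$ to the operator
\[
 (a\phi)(x)=\nu(a)^{n/2}\phi(xa).
\]
The inverse image of the Levi factor then becomes $\GL(Y)\times\wt{\rG}(V_Y)$. These lifts are compatible with conjugation and with direct sum decompositions of $Y$. By the Fourier transform, they are also compatible with the exchange of $Y$ and $Y^*$. So normalized induction $\tau\rtimes\pi_0$ and the normalized Jacquet functor $\rR_Y$ behave as they do for linear groups, with no auxiliary characters.

Now let $X$ be a copy of the $D$-module $U$, and put
\[
 \VV:=X\oplus V\oplus X^*,\qquad \GG:=\rG(\VV),\qquad M:=\Hom_D(X,U)=\End_D(U).
\]
The set $M^\circ$ of invertible elements of $M$ is identified with $\GL(X)$, and it contains $G$. Let $P=(\GL(X)\times G')N$ be the stabilizer of $X$ in $\GG$, with unipotent radical $N$. Each $u\in N$ has components $u_1:V\to X$ and $u_2:X^*\to X$, and every $u_1$ occurs. Let $w\in\GG$ exchange $X$ and $X^*$ and fix $V$ pointwise. Then $w$ normalizes $\GL(X)$ and inverts $\nu$. The big Bruhat cell $PwP$ is dense in $\GG$. (If $\GG$ is an orthogonal group, $P$ meets both of its components because $V\neq0$.)

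The Weil representation for $(U,\VV)$ is $\Omega:=C_c^\infty(M,\omega)$, with the $L^2$ inner product. The groups $\wt G$ and $\wt\GG$ commute on it, and
\begin{equation}\label{E:model}
\begin{aligned}
 (g\phi)(x)&=\omega(g)\,\phi(g^{-1}x), && g\in\wt G,\\
 (g'\phi)(x)&=\omega(g')\,\phi(x), && g'\in\wt G',\\
 (a\phi)(x)&=\nu(a)^{n/2}\,\phi(xa), && a\in\GL(X),\\
 (u\phi)(x)&=\omega\bigl(xu_1,\la x,xu_2\ra\bigr)\,\phi(x), && u\in N.
\end{aligned}
\end{equation}
We lift $w$ to a Fourier transform in the variable $x$. This lift commutes with $\wt G'$, and for a suitable additive Haar measure on $M$ it satisfies
\begin{equation}\label{E:w}
 (w\phi)(0)=\int_M\phi(x)\,dx .
\end{equation}

The central subgroup $N_0:=\{u\in N\mid u_1=0\}$ of $N$ is the space of $\epsilon$-Hermitian forms on $X^*$. Its character group $\widehat N_0$ is therefore the space of $\epsilon$-Hermitian forms on $X$. By \eqref{E:model}, $N_0$ acts on $\phi(x)$ through the character $\mu(x)$, where $\mu(x)$ is the pullback under $x$ of the form on $U$. Put
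\[
 \beta:=\mu(1),\qquad \cO:=\mu(M^\circ).
\]
Then $\cO$ is the $\GL(X)$-orbit of $\beta$. It is open, because $\mu$ is submersive at $1$ when $2\neq0$. Clearly
\[
 \mu^{-1}(\cO)=M^\circ\qquad\text{and}\qquad\mu^{-1}(\beta)=G .
\]

Finally, let $\delta_P$ be the modulus character of $P$, and define the character
\[
 \sigma:=\nu^{n/2}\delta_P^{-1/2}
\]
of $\GL(X)$. Thus $\sigma\rtimes\pi'$ is the space of smooth functions $f:\wt\GG\to\pi'$ with
\begin{equation}\label{E:ind}
 f(ag'uh)=\nu(a)^{n/2}\,\pi'(g')f(h),\qquad a\in\GL(X),\ g'\in\wt G',\ u\in N,\ h\in\wt\GG .
\end{equation}
To compute $\sigma$, put $\kappa:=\dim_F\{d\in D\mid d^\iota=\epsilon d\}/\dim_FD$. A diagonal element of $\GL(X)$ acts with modulus $\nu^m$ on $N/N_0$, with modulus $\nu^{n-1}$ on the off-diagonal entries of $N_0$, and with modulus $\nu^{2\kappa}$ on the diagonal ones. Hence $\sigma=\nu^{(1-m)/2-\kappa}$. In Zelevinsky's classification, this character corresponds to the segment $\{\nu^s\mid s\in S\}$, where
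\begin{equation}\label{E:S}
 S:=\{b-n+1,\dots,b-1,b\},\qquad b:=\frac{n-m}{2}-\kappa .
\end{equation}
Interchanging $U$ and $V$ replaces $\kappa$ by $1-\kappa$, and so it replaces $b$ by $-1-b$. \emph{We may therefore assume that $b<0$.} This assumption is needed only in Section \ref{S:socle}.

\section{\bf Representations of maximal rank}\label{S:rank}

Let $E$ be a smooth representation of $\wt P$. Through the action of $N_0$, it is the space of compactly supported sections of a sheaf on $\widehat N_0$. The stalk at $\beta$ is the twisted Jacquet module $E_\beta$ (see \cite[Sections 1 and 2]{BZ1}). Each compact open set $C\subset\cO$ defines a projector $e_C$ on $E$, and we put $E^\circ:=\sum_Ce_CE$. This is a $\wt P$-stable subspace with $(E^\circ)_\beta=E_\beta$. The functors $E\mapsto E^\circ$ and $E\mapsto E_\beta$ are exact. Since $\cO$ is a single orbit,
\begin{equation}\label{E:stalk}
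 E^\circ=0\qquad\text{if and only if}\qquad E_\beta=0 .
\end{equation}

On $\Omega$, the projector $e_C$ is multiplication by the characteristic function of $\mu^{-1}(C)$. Hence $\Omega^\circ=C_c^\infty(M^\circ,\omega)$ and $\Omega_\beta=C_c^\infty(G,\omega)$. Let $\Omega_1\subset\Omega$ be the $\wt\GG$-subrepresentation generated by $\Omega^\circ$. It is $\wt G$-stable, and $\Omega_1^\circ=\Omega^\circ$. For $\pi\in\Irr(\wt G)$, define
\[
 E(\pi):=(\Omega_1\otimes\pi^\vee)_G .
\]
We regard $\xi\in\Omega_1\otimes\pi^\vee$ as a function $M\to\omega\otimes\pi^\vee$, and write $[\xi]$ for its class. The subspace $E(\pi)^\circ$ is the image of $\Omega^\circ\otimes\pi^\vee$, so it generates $E(\pi)$ under $\wt\GG$.

\begin{lem}\label{L:sigma}
The representation $E(\pi)$ has a largest proper subrepresentation $E(\pi)^-$, and $e_CE(\pi)^-=0$ for all $C$. The irreducible representation
\[
 \Sigma(\pi):=E(\pi)/E(\pi)^-
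\]
satisfies $\Sigma(\pi)^\circ\neq0$, and it determines $\pi$.
\end{lem}

\begin{proof}
We have $E(\pi)_\beta=C_c^\infty(G,\omega\otimes\pi^\vee)_G$. Since $G$ is unimodular, the map $\xi\mapsto\int_Gg^{-1}\cdot\xi(g)\,dg$ gives an isomorphism
\[
 E(\pi)_\beta\cong\omega\otimes\pi^\vee .
\]
By \eqref{E:model}, the stabilizer $G\subset\GL(X)$ of $\beta$ acts diagonally on the right hand side, and $u\in N$ acts by $\omega(u_1,\la1,u_2\ra)\otimes1$. Here $u_1$ runs over all of $W$, so $N$ acts irreducibly on $\omega$. By Schur's lemma, every $N$-stable subspace has the form $\omega\otimes L$ with $L\subset\pi^\vee$. It follows that $E(\pi)_\beta$ is an irreducible representation of $G\ltimes N$. It determines $\pi$, because $\pi^\vee\cong\Hom_N(\omega,E(\pi)_\beta)$ as representations of $\wt G$.

Let $E'\subset E(\pi)$ be a subrepresentation with $E'_\beta\neq0$. Then $(E(\pi)/E')_\beta=0$ by irreducibility. By \eqref{E:stalk}, $E'$ contains $E(\pi)^\circ$, and so $E'=E(\pi)$. Thus every proper subrepresentation has zero stalk at $\beta$, and so does their sum $E(\pi)^-$. This sum is therefore proper, and $\Sigma(\pi)_\beta=E(\pi)_\beta$. The remaining assertions follow from \eqref{E:stalk}.
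\end{proof}

\begin{lem}\label{L:dual}
For every $\pi\in\Irr(\wt G)$, one has $\Sigma(\pi^h)\cong\Sigma(\pi)^h$.
\end{lem}

\begin{proof}
Let $(\,,\,)$ be the invariant sesquilinear pairing of $\omega\otimes\pi^\vee$ with $\omega\otimes(\pi^h)^\vee$. We use the same symbol for the resulting $L^2$ pairing of functions on $M$. For $\xi\in\Omega_1\otimes\pi^\vee$ and $\xi'\in\Omega_1\otimes(\pi^h)^\vee$, put
\[
 B(\xi,\xi'):=\int_G(g\xi,\xi')\,dg .
\]
If $\xi$ is supported in $M^\circ$, the integrand vanishes outside $G\cap(\operatorname{supp}\xi')(\operatorname{supp}\xi)^{-1}$. This set is compact, as $G$ is closed in $M$. The pairing $(\,,\,)$ is $\wt\GG$-invariant and $\Omega^\circ$ generates $\Omega_1$, so the integrand has compact support for every $\xi$. Hence $B$ defines an invariant sesquilinear pairing of $E(\pi)$ with $E(\pi^h)$.

This pairing is non-zero. Indeed, choose vectors $v,v'$ with $(v,v')\neq0$, and a compact open subgroup $K\subset M^\circ$ such that $K\cap G$ fixes $v$. Then
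\[
 B(1_K\otimes v,1_K\otimes v')=\vol_M(K)\,\vol_G(K\cap G)\,(v,v')\neq0 .
\]

The projectors $e_C$ are self-adjoint for $B$, and they kill $E(\pi)^-$. So $E(\pi)^-$ is orthogonal to $E(\pi^h)^\circ$, and then by invariance to all of $E(\pi^h)$. In the same way $E(\pi^h)^-$ is orthogonal to $E(\pi)$. Thus $B$ descends to a non-zero invariant pairing of $\Sigma(\pi)$ with $\Sigma(\pi^h)$.
\end{proof}

We now come to the main step.

\begin{prop}\label{P:transfer}
For all $\pi\in\Irr(\wt G)$ and $\pi'\in\Irr(\wt G')$,
\[
 \Hom_{\wt G'}(\Theta_\psi(\pi),\pi')\cong\Hom_{\wt\GG}(\Sigma(\pi),\sigma\rtimes\pi').
\]
\end{prop}

\begin{proof}
An element of the left hand side is a $G$-invariant, $\wt G'$-equivariant map $T:\omega\otimes\pi^\vee\to\pi'$. By \eqref{E:model} and \eqref{E:ind}, the formula
\[
 \Phi_T[\xi](h):=T\bigl((h\xi)(0)\bigr),\qquad h\in\wt\GG,
\]
defines an intertwining map $\Phi_T:E(\pi)\to\sigma\rtimes\pi'$. By \eqref{E:w},
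\begin{equation}\label{E:atw}
 \Phi_T[\xi](w)=\int_MT(\xi(x))\,dx .
\end{equation}
In particular, $\Phi_T$ determines $T$.

We claim that $\Phi_T$ factors through $\Sigma(\pi)$. Let $[\xi]\in E(\pi)^-$. Then $[e_C\xi]=0$ for every compact open $C\subset\cO$, and \eqref{E:atw} gives
\[
 \int_{\mu^{-1}(C)}T(\xi(x))\,dx=0 .
\]
The integrand has compact support and takes finitely many values. As $C$ increases to $\cO$, the set $\mu^{-1}(C)$ increases to $M^\circ$, whose complement in $M$ has measure zero. Passing to the limit, we find that $\Phi_T[\xi](w)=0$. So all functions in $\Phi_T(E(\pi)^-)$ vanish at $w$. This space is stable under right translation by $\wt\GG$, and hence it is zero, as claimed.

It remains to show that every $\Phi:\Sigma(\pi)\to\sigma\rtimes\pi'$ is of the form $\Phi_T$. Put
\[
 \Lambda(\xi):=\Phi[\xi](w),\qquad\xi\in C_c^\infty(M^\circ,\omega\otimes\pi^\vee).
\]
For $a\in\GL(X)$, \eqref{E:ind} gives $\Lambda(a\xi)=\Phi[\xi](wa)=\nu(a)^{-n/2}\Lambda(\xi)$. The integral $\int\xi(x)\,dx$ transforms in the same way, and $\GL(X)$ acts simply transitively on $M^\circ$. By the uniqueness of Haar measure, there is a linear map $T:\omega\otimes\pi^\vee\to\pi'$ such that
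\[
 \Lambda(\xi)=T\Bigl(\int_{M^\circ}\xi(x)\,dx\Bigr).
\]
The map $\Lambda$ is $G$-invariant, and it is $\wt G'$-equivariant because $w$ commutes with $\wt G'$. Integration is surjective and commutes with both groups, so $T$ has the same two properties.

By \eqref{E:atw}, all functions in $(\Phi-\Phi_T)(\Sigma(\pi)^\circ)$ vanish at $w$. This space is $\wt P$-stable, so these functions vanish on the dense set $\wt Pw\wt P$, and therefore everywhere. Since $\Sigma(\pi)$ is irreducible and $\Sigma(\pi)^\circ\neq0$, we conclude that $\Phi=\Phi_T$.
\end{proof}

\section{\bf Socles of induced representations}\label{S:socle}

In this section we prove the following proposition, which does not involve the theta correspondence.

\begin{prop}\label{P:socle}
For every $\pi'\in\Irr(\wt G')$, the socle $\Sigma'(\pi')$ of $\sigma\rtimes\pi'$ is irreducible. The map $\Sigma'$ is injective and commutes with Hermitian duals.
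\end{prop}

For a representation $\tau$ of $\GL(Y)$, let $\tau^\flat$ be its transport to $\GL(Y^*)$ under $a\mapsto(a^*)^{-1}$, and put $\tau^\dagger:=(\tau^h)^\flat$. We use three standard results.

\begin{itemize}
\item[(G)] \emph{The geometric lemma} (\cite[Theorem 5.2]{BZ2}; for the explicit form see \cite{T,HM}). In the Grothendieck group,
\[
 \rR_{Y'}(\tau\rtimes\pi_0)=\sum(\tau_1\times\rho\times\tau_3^\flat)\boxtimes(\tau_2\rtimes\pi_1).
\]
Here $\tau_1\boxtimes\tau_2\boxtimes\tau_3$ and $\rho\boxtimes\pi_1$ run over the composition factors of the Jacquet modules of $\tau$ and $\pi_0$ respectively. Blocks of size zero are allowed, and $\tau_1\times\rho\times\tau_3^\flat$ is required to be a representation of $\GL(Y')$.

\item[(C)] \emph{Casselman's duality} \cite[Section 4.2]{Ca}. For admissible $\Pi$, one has $\rR_{Y^*}(\Pi^h)\cong\rR_Y(\Pi)^h$ as representations of the common Levi factor.

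\item[(Z)] \emph{Zelevinsky's classification} (\cite{Z}; for division algebras in any characteristic, \cite[Theorem 3.4 and Proposition 3.5]{LM}). The irreducible representations $Z(\fm)$ of general linear groups are in bijection with multisegments $\fm$, and the cuspidal support of $Z(\fm)$ is the union of the segments of $\fm$. If no segment of $\fm$ is linked to a segment of $\fm'$, then $Z(\fm)\times Z(\fm')\cong Z(\fm+\fm')$. Nested segments are not linked.
\end{itemize}

Let $S$ be as in \eqref{E:S}. We say that a representation of $\GL(Y)$ of finite length is \emph{supported in $S$} if the cuspidal supports of its composition factors consist of characters $\nu^s$ with $s\in S$. If $\tau$ is supported in $S$, then $\tau^\flat$ is supported in $-S$ and $\tau^\dagger$ is supported in $S$. Our assumption $b<0$ ensures that
\[
 S\cap(-S)=\emptyset .
\]

For $\Pi$ of finite length, the Jacquet module $\rR_Y(\Pi)$ decomposes according to the cuspidal support of $\GL(Y)$. Let $\rR^S_Y(\Pi)$ be the direct summand supported in $S$. It is an exact functor of $\Pi$. We call $\Pi$ \emph{reduced} if $\rR_Y^S(\Pi)=0$ for all $Y\neq0$. A \emph{datum} for $V$ is a pair $(\tau,\pi_0)$, where $\tau\in\Irr(\GL(Y))$ is supported in $S$ and $\pi_0\in\Irr(\wt\rG(V_Y))$ is reduced, for some totally isotropic $Y$ (possibly zero). Isomorphic submodules $Y$ are conjugate by Witt's theorem, and we take data up to isomorphism. The next lemma holds for any $V$, and in particular for $\VV$.

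\begin{lem}\label{L:data}
For each datum $(\tau,\pi_0)$, the representation $\tau\rtimes\pi_0$ has a unique irreducible subrepresentation $L(\tau,\pi_0)$. The map $L$ is a bijection from the set of data onto $\Irr(\wt\rG(V))$. Moreover, $(\tau^\dagger,\pi_0^h)$ is a datum, and $L(\tau,\pi_0)^h\cong L(\tau^\dagger,\pi_0^h)$.
\end{lem}

\begin{proof}
Consider a term of (G) which contributes to $\rR^S_{Y'}(\tau\rtimes\pi_0)$. The block of $\rho$ has size zero because $\pi_0$ is reduced. The block of $\tau_3$ has size zero because $S\cap(-S)=\emptyset$. Hence $\rR^S_{Y'}(\tau\rtimes\pi_0)=0$ unless $Y'$ embeds in $Y$, and
\[
 \rR^S_Y(\tau\rtimes\pi_0)=\tau\boxtimes\pi_0 .
\]
By Frobenius reciprocity, $\rR_Y^S$ is non-zero on every non-zero subrepresentation of $\tau\rtimes\pi_0$. By exactness, there is only one irreducible subrepresentation $L=L(\tau,\pi_0)$, and $\rR_Y^S(L)=\tau\boxtimes\pi_0$. Up to isomorphism, $Y$ is the largest submodule with $\rR^S_Y(L)\neq0$. So $L$ determines the datum.

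Given an irreducible $\Pi$, choose $Y$ of maximal dimension with $\rR_Y^S(\Pi)\neq0$, and let $\tau\boxtimes\pi_0$ be an irreducible quotient of $\rR_Y^S(\Pi)$. Then $\Pi\hookrightarrow\tau\rtimes\pi_0$. If $\pi_0$ were not reduced, it would embed in some $\rho\rtimes\pi_1$, with $\rho$ a representation of a non-trivial general linear group supported in $S$. We would then have $\Pi\hookrightarrow(\tau\times\rho)\rtimes\pi_1$, contradicting the choice of $Y$. So $\Pi=L(\tau,\pi_0)$.

Finally, (C) gives $\rR^S_{Y^*}(\Pi^h)\cong\rR_Y^S(\Pi)^h$ for all $Y$ and $\Pi$, because $h$ and $\flat$ each change the sign of the exponents. Therefore $\pi_0^h$ is reduced, and $\rR^S_{Y^*}(L^h)\cong\tau^\dagger\boxtimes\pi_0^h$. Frobenius reciprocity now gives $L^h\hookrightarrow\tau^\dagger\rtimes\pi_0^h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:socle}]
Write $\pi'=L(\tau,\pi_0)$ and $\tau=Z(\fm)$. Recall that $\sigma=Z(\Delta)$ for the segment $\Delta=\{\nu^s\mid s\in S\}$. Since $\tau$ is supported in $S$, every segment of $\fm$ is contained in $\Delta$. By (Z),
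\[
 \sigma\times\tau\cong Z(\Delta+\fm)\cong\tau\times\sigma .
\]
This representation is irreducible, is supported in $S$, and determines $\tau$. So $(\sigma\times\tau,\pi_0)$ is a datum for $\VV$. Since $\sigma\rtimes\pi'$ embeds in $(\sigma\times\tau)\rtimes\pi_0$, Lemma \ref{L:data} shows that its socle is
\[
 \Sigma'(\pi')=L(\sigma\times\tau,\pi_0).
\]
By the same lemma, this representation determines $(\tau,\pi_0)$, and hence $\pi'$. As $\sigma$ is a real power of $\nu$, we have $\sigma^\dagger=\sigma$, so that $(\sigma\times\tau)^\dagger\cong\tau^\dagger\times\sigma\cong\sigma\times\tau^\dagger$. Consequently
\[
 \Sigma'(\pi')^h\cong L(\sigma\times\tau^\dagger,\pi_0^h)\cong\Sigma'(\pi'^h).\qedhere
\]
\end{proof}

\section{\bf Proof of Proposition \ref{P:main}}

Order the pair so that $b<0$. By Lemmas \ref{L:sigma} and \ref{L:dual}, the map $\Sigma$ is injective and commutes with Hermitian duals. By Proposition \ref{P:socle}, the same is true of $\Sigma'$. Since $\Sigma(\pi)$ is irreducible, any map from it to $\sigma\rtimes\pi'$ lands in the socle. Proposition \ref{P:transfer} therefore gives
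\[
 \mult(\pi,\pi')=\dim\Hom_{\wt\GG}(\Sigma(\pi),\Sigma'(\pi')).
\]
By Schur's lemma, this is $1$ if $\Sigma(\pi)\cong\Sigma'(\pi')$ and $0$ otherwise. Proposition \ref{P:main} follows, and with it Theorem \ref{T:main}. \qed

\end{document}
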